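\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\CP{{\mathbb{CP}}}
\def\bA{{\mathbb A}}
\def\bB{{\mathbb B}}
\def\bC{{\mathbb C}}
\def\cM{{\mathcal M}}
\def\cV{{\mathcal V}}
\def\cH{{\mathcal H}}
\def\fg{{\mathfrak g}}
\def\fsp{{\mathfrak{sp}}}
\def\fu{{\mathfrak u}}
\def\vol{{\rm vol}}
\def\dv{{\rm div}\,}
\def\Rm{{\rm Rm}}

\begin{document}

\begin{center}
{\large\bf Uniqueness of the Spin(7) Metrics Asymptotic\\ to the Cone over $\CP^3$}

\vspace{10pt}
Claude. Autonomous unpublished manuscript

\vspace{15pt}
\underline{ABSTRACT}
\end{center}

We classify the complete 8-manifolds with holonomy contained in Spin(7)
whose curvature decays quadratically and whose asymptotic cone is the
$G_2$ cone over the squashed $\CP^3$. Nothing is assumed about symmetry,
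topology or the rate of approach to the cone. They are the metrics
$\bA_8$, $\bB_8$ and $\bB_8^\pm$ of Cveti\v{c}, Gibbons, L\"u and Pope,
and the products of a circle with a Bryant--Salamon $G_2$ metric. If the
base of the cone is instead the quotient of $\CP^3$ by the fibrewise
antipodal map, they are the $\bC_8$ metrics and their free $\Z_2$
quotients. The symmetry is obtained by comparing the number of harmonic
vector fields of linear growth with the number of exact anti-self-dual
4-forms.

\section{Introduction}

The first complete metric of holonomy Spin(7) was an asymptotically
conical one, on the bundle of chiral spinors over $S^4$ \cite{BS,GPP}.
Cveti\v{c}, Gibbons, L\"u and Pope \cite{CGLP} then found examples which
they called asymptotically locally conical (ALC). At large distance these
resemble a circle bundle, with fibres of fixed length, over a
seven-dimensional cone. They are the metric $\bA_8$ on $\R^8$, and a
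one-parameter family on the spin bundle consisting of two branches
$\bB_8^\pm$ and the metric $\bB_8$ between them. A further family
$\bC_8$, on the canonical bundle of $\CP^3$, was found numerically in
\cite{CGLP2}. Bazaikin \cite{Baz1,Baz2} proved that it exists, and
determined the complete solutions of the underlying ordinary differential
equations. Many ALC Spin(7) metrics with other cones are now known
\cite{Fos,Leh,Chi}. To our knowledge it has remained open whether the
metrics of \cite{CGLP} are the only ones with their behaviour at
infinity, once the cohomogeneity one ansatz is given up.

In this paper we show that they are. In the notation of \cite{CGLP},
recalled in section 2, the relevant cone is
\begin{equation}
g_C=dr^2+r^2\,(R_1^2+R_2^2+\tfrac12P_a^2)\,.\label{cone}
\end{equation}
It has holonomy $G_2$, and its base is the squashed (nearly K\"ahler)
Einstein metric on $\CP^3$, which is the only metric on $\CP^3$ that we
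shall use. Let $\iota$ be the free, orientation-reversing isometry given
by the antipodal map on the fibres of $\CP^3\to S^4$. Let $\cM_7$ be the
complete $G_2$ manifold of \cite{BS,GPP} that is an $\R^3$ bundle over
$S^4$.

\begin{thm}\label{main}
Let $(M,g)$ be a complete connected 8-manifold with a parallel Cayley form
$\Phi$, let $p\in M$, and let $\Sigma$ be $\CP^3$ or $\CP^3/\iota$.
Suppose that
\begin{itemize}
\item[(i)] $|\Rm|=O({\rm dist}(p,\cdot)^{-2})$;
\item[(ii)] as $\lambda\to\infty$, $(M,\lambda^{-2}g,p)$ converges in the
pointed Gromov--Hausdorff sense to the cone over $\Sigma$, based at its
vertex.
\end{itemize}
If $\Sigma=\CP^3$, then up to scale $M$ is isometric to $\bA_8$, to
$\bB_8$, to a member of $\bB_8^+$ or $\bB_8^-$, or to a Riemannian product
$S^1\times\cM_7$. If $\Sigma=\CP^3/\iota$, then up to scale $M$ is
isometric to a member of the $\bC_8$ family or to its quotient by a free
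involution.
\end{thm}

Every ALC metric with one of these cones satisfies (i) and (ii), so the
lists are exact. However, we do not assume that $M$ is ALC. The existence
of a limiting circle length and of a rate of convergence is part of the
conclusion. It follows that $\bA_8$ is, up to scale, the only Spin(7)
metric on $\R^8$ with these asymptotics. It also follows that for
$\Sigma=\CP^3$ the circle bundle at infinity is the Hopf bundle or is
trivial, so that $\bA_8$, unlike Taub--NUT, has no smooth multi-centre
analogues with the same cone. By contrast, $\bA_8$ is not isolated as a
Ricci-flat metric: it lies in a continuous family whose other members have
generic holonomy \cite{Chi2}.

The closest earlier results are in lower dimensions. Minerbe \cite{Min}
classified the ALF hyperk\"ahler 4-manifolds of cyclic type. Karigiannis
and Lotay \cite{KL} proved uniqueness of the Bryant--Salamon $G_2$
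metrics, and Foscolo, Haskins and Nordstr\"om \cite{FHN} proved uniqueness
theorems for ALC $G_2$ metrics. From these papers we take the plan of
extending symmetries inwards from infinity, and the idea that exactness of
the Lie derivative of the calibrating form should force it to vanish. The
arguments of \cite{KL,FHN} rest on deformation theory in weighted spaces,
and start from polynomial convergence to a fixed model. That is not
available under (i) and (ii), and we count dimensions instead. We use the
three-annulus method of Simon \cite{Sim}, in the form developed for
harmonic functions by Ding \cite{Ding} and Xu \cite{Xu}. The use of
harmonic vector fields as candidates for Killing vectors follows Brendle
\cite{Bre}. The spectral input is a theorem of Schwahn \cite{Sch}.

Two questions are left open. We have not been able to remove (i), or to
weaken (ii) to convergence along a single sequence of scales. (In four
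dimensions, uniqueness of the asymptotic cone has recently been deduced
from quadratic curvature decay \cite{LZ}.)

Section 2 treats the case where $Sp(2)$ acts, and sections 3 to 5 show
that it always does. Each proposition records the outcome of the argument
that precedes it.

\section{First-order equations for invariant Spin(7) metrics}

In this section $M$ is as in Theorem \ref{main}, and we suppose also that
$Sp(2)$ acts on $M$ preserving $\Phi$. The differential equations below
are those of \cite{CGLP,CGLP2,Baz1}. We derive them again because we must
know that no invariant structure has been missed.

\subsection{Seven-dimensional orbits; local analysis}

On $S^7=Sp(2)/Sp(1)_L$ we use the forms of \cite{CGLP}. Thus $P_a^2$ is
the unit metric on $S^4$, with volume form $\vol_4$ and self-dual 2-forms
$J^i$, and $R_1^2+R_2^2+R_3^2$ is the unit metric on the $S^3$ fibres.
With $(ijk)$ cyclic and wedge products understood,
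\begin{equation}
dR_i=-2R_jR_k-\tfrac12J^i\,,\quad dJ^i=2R_kJ^j-2R_jJ^k\,,\quad
J^iJ^l=2\delta^{il}\,\vol_4\,.\label{str}
\end{equation}
The group $Sp(1)_R$ acts on the right, rotating the $R_i$ and the $J^i$ as
vectors. Let $U(1)_i\subset Sp(1)_R$ be the circle dual to $R_i$, so that
$\CP^3=S^7/U(1)_3$.

Suppose that the principal isotropy algebra is $\fsp(1)_L$. The principal
orbits are then $S^7/\Gamma$, with $\Gamma\subset Sp(1)_R$ finite. We pull
back to $S^7$, and let $t$ be arc length normal to the orbits. For any
invariant $G_2$-structure, the 3-plane fixed by $Sp(1)_L$ is associative,
and the 3-form identifies it with the span of the $J^i$. Hence, after
changing the overall sign of $\Phi$ if necessary,
$\Phi=dt\wedge\varphi+\psi$ with
\begin{equation}
\varphi=-e^1e^2e^3+c^2\sum_i e^iJ^i\,,\qquad
\psi=-c^4\,\vol_4+c^2\sum_i e^je^kJ^i\,,\label{cayley}
\end{equation}
where $e^i=2\sum_lA_{il}R_l$, $A(t)\in GL(3,\R)$ and $c(t)>0$.

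The equation $d\Phi=0$ says that $\psi$ is closed on $S^7$ and that
$\dot\psi=d\varphi$. By (\ref{str}), the first condition holds exactly
when $A$ is symmetric. We can therefore use $Sp(1)_R$ to make
$A={\rm diag}(a_1,a_2,a_3)$ at one value of $t$. Since $\psi$ determines
$c$ and $\pm A$, the second condition is an ordinary differential equation
for $(c,A)$. For diagonal $A$ it reads
\[
\frac{d}{dt}\,c^4=2c^2(a_1+a_2+a_3)\,,\qquad
\frac{d}{dt}\,(c^2a_ja_k)=a_1a_2a_3+c^2(a_j+a_k-a_i)\,,
\]
with no off-diagonal terms, so $A$ remains diagonal. Thus
$g=dt^2+4\sum a_i^2R_i^2+c^2P_a^2$, where
\begin{equation}
\dot a_i=\frac{a_i^2-(a_j-a_k)^2}{2a_ja_k}-\frac{a_i^2}{c^2}\,,\qquad
\dot c=\frac{a_1+a_2+a_3}{2c}\,.\label{ode}
\end{equation}
Subtracting two of these equations gives
\begin{equation}
\frac{d}{dt}(a_i-a_j)=(a_i-a_j)\Big[\frac{(a_i+a_j)^2-a_k^2}{2a_1a_2a_3}
-\frac{a_i+a_j}{c^2}\Big]\,.\label{diff}
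\end{equation}

When $a_1=a_2=a$ and $a_3=b$, (\ref{ode}) is the system of \cite{CGLP}.
In this case put $v=2a/b$ and $w=(a-b)c^2/a^3$, and let a prime denote
$d/d\eta$, where $d\eta=a\,c^{-2}dt$. Then
\begin{equation}
w'=2w(2-w)\,,\qquad v'=(w-1)\,v+2\,,\qquad (\log c)'=1+\frac1v\,.
\label{wv}
\end{equation}
The phase-plane variables of \cite{CGLP} are $v$ and $z=1/(w-1)$.

\subsection{Globally-defined solutions}

We shall see in section 5 that, after the axes are relabelled,
\begin{equation}
\frac{4a_1^2}{t^2}\to1\,,\quad \frac{4a_2^2}{t^2}\to1\,,\quad
\frac{2c^2}{t^2}\to1\,,\quad \frac{a_3}{t}\to0
\qquad(t\to\infty)\,,\label{asym}
\end{equation}
and for now we assume this. The $a_i$ have constant signs on the principal
orbits, and the equation for $c$ then forces $a_1,a_2>0$. If also $a_3>0$,
then $t$ times the bracket in (\ref{diff}), for $(i,j)=(1,2)$, tends to
$+\infty$. So $a_1-a_2$ either vanishes or grows faster than every power
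of $t$. Hence
\begin{equation}
a_3>0\quad\Longrightarrow\quad a_1\equiv a_2\,.\label{biax}
\end{equation}

By (ii) and the Cheeger--Gromoll splitting theorem, neither $M$ nor a
double cover of it has two ends. There is therefore exactly one
non-principal orbit $Sp(2)/K$, which we place at $t=0$, and its dimension
is less than seven. The quotient of $K$ by the principal isotropy group is
the normal sphere. Since $K$ contains $Sp(1)_L$, its identity component
$K_0$ is one of the following three groups.

\medskip\noindent
$\bullet$ $K_0=Sp(2)$. The orbit is a point and $\Gamma$ is trivial.
Smoothness gives $2|a_i|\sim t$ and $2c\sim t$ as $t\to0$, and the
equation for $c$ shows that $a_3<0$. The bracket in (\ref{diff}) for
$(i,j)=(1,2)$ is asymptotic to $-7/t$. So $|a_1-a_2|$ is non-increasing
for small $t$, and it must vanish. As $t\to0$ we have $\eta\to-\infty$ and
$(w,v)\to(2,-2)$. By (\ref{wv}), $w\equiv2$ and $v+2$ is a multiple of
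$e^\eta$. The multiple is negative by (\ref{asym}), and can be made $-1$
by shifting $\eta$. The solution is thus unique up to scale. It has $z=1$,
with $v$ running from $-2$ to $-\infty$, and is the metric $\bA_8$.

\medskip\noindent
$\bullet$ $K_0=Sp(1)_L\times Sp(1)_R$. The normal sphere is $S^3/\Gamma$,
so $\Gamma$ is trivial, and the orbit is $S^4$. Smoothness gives $c(0)>0$
and $2|a_i|=t+O(t^3)$. From (\ref{ode}), $\dot a_3(0)=\frac12$. So
$a_3>0$, and (\ref{biax}) gives $a_1=a_2$. By (\ref{diff}) the sign of
$a-b$ is constant, and by (\ref{asym}) it is positive. Thus $w$ is
positive, and it is bounded near $t=0$ because $a-b=O(t^3)$. We may take
$\eta=0$ at $t=0$. Then (\ref{wv}) shows that $(w,v)$ starts from $(q,2)$
for some $0<q<\infty$, and that $q$ and $c(0)$ determine the metric. These
are the solutions listed in section 3.3 of \cite{CGLP}, with
$z_0=1/(q-1)$. They are $\bB_8^+$ for $0<q<2$, $\bB_8$ for $q=2$, and
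$\bB_8^-$ for $q>2$.

\medskip\noindent
$\bullet$ $K_0=Sp(1)_L\times U(1)$. Exactly one function $a_i$ vanishes at
$t=0$, and $\dot a_i(0)\ne0$. The equation for $a_j$ gives
$a_j(0)^2=a_k(0)^2$. The equation for $a_i$ then gives $a_j(0)=-a_k(0)$
and $\dot a_i(0)=2$. As $a_1,a_2>0$, we may suppose that $i=1$, and so
\begin{equation}
a_1(0)=0\,,\qquad a_2(0)=-a_3(0)=\mu\,c(0)\,,\qquad\mu>0\,.\label{c8}
\end{equation}
The orbits of $U(1)_1$ in $S^7$ have length $4\pi a_1\sim8\pi t$, so
smoothness requires $\Gamma\cap U(1)_1=\Z_4$. The metric singles out axis
1 for small $t$ and axis 3 for large $t$, and $\Gamma$ must preserve both.
Hence $\Gamma$ is $\Z_4$ or the quaternion group of order 8. In the second
case $M$ has a double cover with $\Gamma=\Z_4$. Bazaikin \cite{Baz1}
proved that the complete smooth solutions of (\ref{ode}) satisfying
(\ref{c8}) are, up to scale, one for each $0<\mu\le1$. (See also
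\cite{BM}, where $A_i=-2a_i$ and $B=2c$.) The solution with $\mu=1$ is
Calabi's ALE metric, which violates (\ref{asym}). Those with $\mu<1$ form
the $\bC_8$ family.

\medskip
By (\ref{asym}) the base of the asymptotic cone is the quotient of
$S^7/U(1)_3$ by $\Gamma$. This is $\CP^3$ in the first two cases and
$\CP^3/\iota$ in the third. We have proved

\begin{prop}\label{seven}
If the principal isotropy algebra is $\fsp(1)_L$ and (\ref{asym}) holds,
then the conclusion of Theorem \ref{main} holds.
\end{prop}

\subsection{Six-dimensional orbits}

Now let the principal isotropy algebra be $\fsp(1)_L\oplus\fu(1)$. It acts
trivially on the normal plane of a principal orbit, and annihilates no
non-zero tangent vector of the orbit. So, up to a covering, $M$ is locally
$S\times\CP^3$ for a surface $S$, with
\[
g=g_S+4a^2(R_1^2+R_2^2)+c^2P_a^2\,,
\]
where $a$ and $c$ are positive functions on $S$. An orthonormal coframe
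$(e^0,e^3)$ of $S$ determines, through $\Phi$, an invariant
$SU(3)$-structure on each orbit. Such a structure is fixed by the metric,
apart from the sign of its 2-form and the phase of its 3-form. These are
changed by reflecting and rotating the coframe. We may therefore take
$\pm\Phi=e^0\wedge\varphi+\psi$ as in (\ref{cayley}), with $e^1=2aR_1$ and
$e^2=2aR_2$. Using (\ref{str}), $d\Phi=0$ becomes
\[
d(c^4)=4ac^2e^0\,,\quad d(a^2c^2)=2ac^2e^0\,,\quad d(ac^2e^0)=0\,,\quad
d(ac^2e^3)=(a^2+c^2)\,e^0e^3\,.
\]
The first two equations show that $\kappa=c^4-2a^2c^2$ is constant, and
that $d(ac^2)=(a^2+c^2)e^0$. The last two then give $de^0=de^3=0$. Writing
$e^0=dt$, we see that $g$ is locally the product of a line with the
7-metric determined by $\kappa$ and $\dot c=a/c$.

If $\kappa\le0$ then $\dot c\ge1/\sqrt2$, so $c$ reaches zero at finite
distance along the geodesic tangent to $-\partial_t$. There the curvature
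blows up if $\kappa=0$, and the length of a Killing vector blows up if
$\kappa<0$. Both are impossible in a complete manifold. So $\kappa>0$, and
the 7-metric is that of $\cM_7$. By analyticity, the universal cover of
$M$ is $\R\times\cM_7$.

The deck transformations preserve the splitting and commute with $Sp(2)$.
The only equivariant maps of $\CP^3$ are $1$ and $\iota$, so they act on
$\cM_7$ by $\pm1$ on the $\R^3$ fibres. They also preserve orientation,
so one that acts by $-1$ reflects $\R$ and has a fixed point. Hence they
are translations of $\R$, and by (ii) they are not all trivial. This gives

\begin{prop}\label{six}
If the principal isotropy algebra is $\fsp(1)_L\oplus\fu(1)$, then
$M=S^1\times\cM_7$ and $\Sigma=\CP^3$.
\end{prop}

\section{Growth of harmonic fields}

From now on $M$ satisfies only the hypotheses of Theorem \ref{main}.

\subsection{The limit at infinity}

Let $C$ be the cone over $\Sigma$ with its vertex removed. Take any
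sequence $\lambda_n\to\infty$ of powers of two, and put
$g_n=\lambda_n^{-2}g$. Since $g$ is Ricci-flat, (i) implies the
corresponding bounds on all derivatives of the curvature. The $g_n$
therefore collapse to $C$ with bounded geometry away from the vertex.

We recall what the theory of such collapse \cite{Fuk,CFG} provides; see
\cite{SZ} for its use on annuli in Ricci-flat manifolds. Over annuli
exhausting $C$ there are circle bundles $\pi_n$, whose total spaces are
open subsets of $M$. They realise the Gromov--Hausdorff convergence, and
their derivatives of each order are bounded over compact sets. For a small
ball $U\subset C$, and along a subsequence, the universal covers of
$\pi_n^{-1}(U)$ converge smoothly to a Ricci-flat metric
\[
g_C+\phi^2(ds+{\cal A})^2
\]
on $U\times\R$, where $\phi$ and $\cal A$ are defined on $U$. The deck
groups converge to the translations in $s$. The lengths of the fibres,
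suitably normalised, converge to $\phi$.

Put ${\cal F}=d{\cal A}$. As $g_C$ is itself Ricci-flat, the Kaluza--Klein
equations for the limit are
\[
\nabla_i\nabla_j\phi=-\tfrac12\phi^3{\cal F}_{ik}{\cal F}_j{}^k\,,\qquad
\nabla^i\nabla_i\phi=\tfrac14\phi^3{\cal F}_{ij}{\cal F}^{ij}\,.
\]
Comparing the trace of the first with the second gives ${\cal F}=0$, and
then $\nabla^2\phi=0$. The cone has holonomy $G_2$ and hence no parallel
vector field, even locally. So $\phi$ is constant. The local limit is thus
always the product $\hat C=C\times\R$ with metric $g_C+ds^2$, and the
normalised volume measures converge to that of $C$.

Call a tensor on $\hat C$ {\it invariant} if it is independent of $s$.
When $\Sigma=\CP^3/\iota$, the orientation of $M$ forces the fibre
direction to be twisted by the orientation bundle of $C$. In that case we
form $\hat C$ from the double cover of $C$, and require invariance under
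$(x,s)\mapsto(\iota x,-s)$ as well. We say that tensors on $(M,g_n)$
{\it converge} if their lifts to the local covers converge smoothly. The
limit is then invariant. Conversely, splitting $TM$ into $\ker d\pi_n$ and
its orthogonal complement transplants any invariant tensor to a sequence
converging to it. The Cayley forms of the $g_n$ subconverge to a parallel
Cayley form on $\hat C$. This is unique up to sign and $s\mapsto-s$,
neither of which will matter.

Patching the radial components of the bundle maps over successive dyadic
annuli gives a smooth proper function on $M$, which we also call $r$, such
that $r/\lambda_n$ converges to the radial coordinate. In particular, at
infinity
\begin{equation}
r/{\rm dist}(p,\cdot)\to1\,,\qquad|\nabla r|\to1\,,\qquad
\tfrac12\nabla^2r^2\le(1+o(1))\,g\,.\label{rfun}
\end{equation}

\subsection{The degree of a solution}

Write $\Lambda^2=\Lambda^2_7\oplus\Lambda^2_{21}$ for the decomposition
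under Spin(7), and $\Lambda^4_-$ for the 4-forms of duality opposite to
$\Phi$. We consider the linear equations
\[
\begin{array}{lll}
{\rm(H)}&\nabla^*\nabla u=0\,,&\hbox{$u$ a section of $TM$ or of $\Lambda^2_7$}\,,\\[2pt]
{\rm(A)}&du=0\,,&\hbox{$u$ a section of $\Lambda^4_-$}\,.
\end{array}
\]
Solutions of (A) are harmonic forms. So in both cases solutions are
analytic, and obey uniform interior estimates on the local covers of the
$g_n$. In case (H), $|u|^2$ is subharmonic. Let $\|u\|_\lambda$ be the root
mean square of $|u|$ over $\{\lambda\le r\le2\lambda\}$. When rescaling
the metric we rescale $u$ so as to keep its pointwise norm.

By a {\it model solution} we mean an invariant solution on $\hat C$. In
case (A) it may be defined on any annulus. In case (H) we require it to be
defined on a region $0<r<r_0$ and bounded near the vertex. It is
homogeneous of degree $\xi$ if $\nabla_Vu=\xi u$, where $V=r\partial_r$.
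Let $\cV_\xi$ be the space of such solutions, and call $\xi$ a {\it rate}
if $\cV_\xi\ne0$.

In case (H), radial parallel transport gives
\begin{equation}
\nabla^*\nabla=-\partial_r^2-6r^{-1}\partial_r+r^{-2}\,\bar\nabla^*\bar\nabla\,,
\label{rough}
\end{equation}
where $\bar\nabla$ is the restriction of the connection to $r=1$. The
homogeneous solutions correspond to eigensections of
$\bar\nabla^*\bar\nabla$ with eigenvalue $\xi(\xi+5)\ge0$. Only the roots
$\xi\ge0$ give model solutions, and those with $\xi=0$ are parallel.

In case (A), $u$ is determined by its part
$r^4\beta_4+r^3ds\wedge\beta_3$ tangent to the level sets of $r$, where
$\beta_3$ and $\beta_4$ are $r$-dependent forms on $\Sigma$. The equation
says that $\beta=\beta_4+ds\wedge\beta_3$ is closed on $\Sigma\times\R$,
and that $r\partial_r\beta=B\beta$. Here
$B=\pm\,d{*}-{\rm diag}(4,3)$, with $d$ and $*$ taken on $\Sigma\times\R$.
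On closed invariant forms $B$ is self-adjoint with compact resolvent.

In both cases, therefore, the rates form a discrete set and the $\cV_\xi$
are finite-dimensional. Every model solution is a sum of homogeneous ones
which are orthogonal on each level set, and so
\begin{equation}
\|u\|_\lambda^2=\sum_\xi m_\xi\,\lambda^{2\xi}\,,\qquad m_\xi\ge0\,.
\label{expand}
\end{equation}

Suppose that $\nu$ is not a rate. We claim that there is a $\lambda_\nu$
such that, for every power of two $\lambda\ge\lambda_\nu$ and every
non-zero solution on $\{r\le8\lambda\}\subset M$,
\begin{equation}
\|u\|_{2\lambda}\ge2^\nu\|u\|_\lambda\quad\Longrightarrow\quad
\|u\|_{4\lambda}>2^\nu\|u\|_{2\lambda}\,.\label{three}
\end{equation}
If not, take counterexamples at scales $\lambda_n\to\infty$, normalised by
$\|u\|_{2\lambda_n}=1$. They subconverge on $1<r<8$. In case (H) the
maximum principle extends this to $0<r<8$, with a limit that is bounded
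near the vertex. The limit is a model solution with $\|u\|_2=1$,
$\|u\|_1\le2^{-\nu}$ and $\|u\|_4\le2^\nu$. By (\ref{expand}),
\[
0\ge2^{2\nu}\|u\|_1^2+2^{-2\nu}\|u\|_4^2-2\|u\|_2^2
=\sum_\xi m_\xi\,2^{2\xi}\,(2^{\nu-\xi}-2^{\xi-\nu})^2>0\,,
\]
which is absurd. This proves (\ref{three}).

For a non-zero solution on all of $M$, put
$\theta_j(u)=\log_2(\|u\|_{2^{j+1}}/\|u\|_{2^j})$. By (\ref{three}), for
each $\nu$ that is not a rate, $\theta_j$ is eventually above $\nu$ or
eventually below it. So $\theta_j$ has a limit in $[-\infty,\infty]$,
which we call $\deg u$. Interior estimates give
$|\nabla^ku|=O(r^{\nu-k})$ for every $\nu>\deg u$. In case (H) the maximum
principle gives $\deg u\ge0$.

Let $W$ be a finite-dimensional space of solutions whose non-zero elements
all have the same finite degree $\xi$. Then $\theta_j\to\xi$ uniformly on
$W\setminus\{0\}$. Indeed, if $\nu>\xi$ is not a rate, (\ref{three})
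forces $\theta_j<\nu$ whenever $2^j\ge\lambda_\nu$. If $\nu<\xi$ is not a
rate, the condition $\theta_j(u)>\nu$ is open in $u$ and, once
$2^j\ge\lambda_\nu$, persists as $j$ increases. Compactness of the unit
sphere of $W$ then gives uniformity.

It follows that bases of $W$ orthonormal for $\|\cdot\|_{\lambda_n}$
subconverge on all of $\hat C$ to orthonormal model solutions. These
satisfy $\|u\|_{2^l}=2^{l\xi}$ for all $l\in\Z$, so by (\ref{expand}) they
lie in $\cV_\xi$. Hence $\dim W\le\dim\cV_\xi$. A general $W$ is filtered
by the subspaces on which the degree is at most a given number. Choosing
complements in this filtration, we obtain

\begin{prop}\label{upper}
Let $W$ be a finite-dimensional space of solutions of (H) or (A) on $M$,
whose non-zero elements have degrees in a bounded interval $I$. Then
$\dim W\le\sum_{\xi\in I}\dim\cV_\xi$.
\end{prop}

\subsection{Harmonic vector fields}

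For vector fields there is a converse. Let
${\cal Y}=\bigoplus_{0\le\xi\le1}\cV_\xi$, and choose $\nu>1$ so that
$(1,\nu]$ contains no rate. For $Y\in{\cal Y}$, solve $\nabla^*\nabla X=0$
on $\{r\le16\lambda_n\}$, with the transplant of $Y$ as boundary value.
The maximum principle bounds the solutions, and Schauder estimates on the
local covers give subconvergence up to the boundary. The limit is a model
solution equal to $Y$ at $r=16$, so it is $Y$.

We thus have spaces $W_n$ of harmonic fields converging to $\cal Y$. Every
$Y\in{\cal Y}$ has $\|Y\|_2\le2\|Y\|_1$. So for large $n$ we have
$\dim W_n=\dim{\cal Y}$, and every non-zero $X\in W_n$ satisfies
\begin{equation}
\|X\|_{2\lambda}<2^\nu\|X\|_\lambda\label{doubling}
\end{equation}
at $\lambda=\lambda_n$. By (\ref{three}), it satisfies (\ref{doubling})
for all powers of two with $\lambda_\nu\le\lambda\le\lambda_n$. Choose
bases of the $W_n$ that are orthonormal at one fixed such scale. They are
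bounded on compact subsets of $M$, by (\ref{doubling}) and the maximum
principle. So they subconverge to orthonormal harmonic fields on $M$.
These have degree at most $\nu$, and hence at most 1.

To bound $\dim{\cal Y}$ from below, let $\delta=1$ if $\Sigma=\CP^3$ and
$\delta=0$ otherwise. Let $N$ be the dimension of the span of the
homogeneous harmonic functions on $C$ with degree in $(1,2]$. The space
$\cal Y$ contains the gradients of these functions, the field $V$, the ten
Killing vectors of $\fsp(2)$ and, if $\delta=1$, the field $\partial_s$.
Their covariant derivatives are respectively trace-free symmetric, pure
trace, antisymmetric and zero, so they are independent. We conclude with

\begin{prop}\label{lower}
There is a space $\cH$ of harmonic vector fields on $M$, of dimension
$N+11+\delta$, whose non-zero elements have degree at most 1.
\end{prop}

\section{Anti-self-dual harmonic 4-forms}

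\subsection{Exact forms of rapid decay}

Let $\sigma=d\alpha$ be an anti-self-dual 4-form on $M$, and suppose that
$|\sigma|=O(r^{-4-\epsilon})$ for some $\epsilon>0$. We assume nothing
about the growth of $\alpha$. Let $f_\tau$ be the flow of $V=r\nabla r$.
By (\ref{rfun}), given $\epsilon'>0$, we have
\[
|df_\tau|\le e^{(1+\epsilon')\tau}\,,\qquad
r\circ f_\tau\ge e^{(1-\epsilon')\tau}\,r\qquad(\tau\ge0)
\]
outside a compact set. Taking $\epsilon'$ small, we find
$|f_\tau^*\sigma|=O(e^{-\epsilon\tau/2}\,r^{-4-\epsilon})$ there. The
3-forms
\[
\alpha_T=-\int_0^Ti_Vf_\tau^*\sigma\,d\tau
\]
are therefore $O(r^{-3-\epsilon})$ uniformly in $T$, and they satisfy
$d\alpha_T=\sigma-f_T^*\sigma$.

Let $S$ be the closed hypersurface $r=\lambda$. Stokes' theorem, applied
first to $\{r\le\lambda\}$ and then to $S$, gives
\[
-\int_{r\le\lambda}|\sigma|^2=\int_S\alpha\wedge\sigma
=\int_S\sigma\wedge\alpha_T+\int_S\alpha\wedge f_T^*\sigma\,.
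\]
The last term tends to zero as $T\to\infty$. The one before it is
$O(\lambda^{-7-2\epsilon}\,{\rm area}(S))$. By Bishop's volume bound and
the coarea formula, ${\rm area}(S)=O(\lambda^7)$ along some sequence
$\lambda\to\infty$. Hence $\sigma=0$, and we have

\begin{prop}\label{vanish}
A non-zero exact anti-self-dual 4-form on $M$ has degree at least $-4$.
\end{prop}

The argument works for either duality. The exponent is sharp, since the
$L^2$ harmonic form on $\bA_8$ found in \cite{CGLP} is exact and decays
like $r^{-4}$.

\subsection{Homogeneous forms on the cone}

We next count the rates of (A) in $[-4,0]$. The action of
$\mathfrak{gl}(8)$ on $\Phi$ identifies trace-free symmetric tensors $h$
with anti-self-dual 4-forms. If the 4-form is closed, then
\begin{equation}
\nabla^*\nabla h-2\mathring Rh=0\,,\qquad\dv h=0\,,\label{lich}
\end{equation}
where $(\mathring Rh)_{ij}=R_{ikjl}h^{kl}$. This is standard
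\cite{Wang,Joy}: $d+d^*$ corresponds to a twisted Dirac operator, whose
square is the Lichnerowicz operator and whose component along the parallel
spinor is the divergence. So it is enough to count the invariant
trace-free solutions of (\ref{lich}) on $\hat C$ that are homogeneous of
degree $\xi\in[-4,0]$. (Such solutions on general Ricci-flat cones are
studied in \cite{KS}; we give a direct argument.)

Write $h=\bar h+2\gamma\,ds+f\,ds^2$, where $\bar h$, $\gamma$ and $f$ are
tensors on $C$. Both $\gamma$ and $f$ are annihilated by $\nabla^*\nabla$.
By (\ref{rough}), a non-zero homogeneous solution of this equation with
degree in $(-5,0]$ has degree 0 and is parallel. So $\gamma=0$, and $f$ is
a constant which vanishes unless $\xi=0$. At the cost of {\it one}
dimension in total, we may assume $f=0$. Then $\bar h$ is a trace-free
solution of (\ref{lich}) on $C$.

Put $\omega=\bar h(V,\cdot)$ and $F=\bar h(V,V)$. On the cone $\nabla V$
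is the identity, and contracting $V$ with the curvature gives zero. Hence
\[
\nabla^*\nabla\omega=0\,,\qquad\dv\omega=0\,,\qquad\nabla^*\nabla F=0\,.
\]
The form $\omega$ has degree $\xi+1\ge-3$, so it vanishes unless
$\xi>-1$. Thus $F$ is either zero or a harmonic function of degree
$\xi+2\in(1,2]$. At the cost of $N$ further dimensions in total, we may
assume $F=0$.

Now $\omega=r^{\xi+2}\omega_0$, where $\omega_0$ is a coclosed 1-form on
$\Sigma$ with Hodge eigenvalue $(\xi+2)(\xi+5)\le10$. The Einstein
constant of $\Sigma$ is 5. By Bochner's formula, the eigenvalues on
coclosed 1-forms are therefore at least 10, with equality only for Killing
forms. So if $\omega\ne0$, then $\xi=0$ and $\omega$ is dual to a Killing
vector $Z$ of $C$. But then $\bar h(Z,\cdot)$ is divergence-free, whereas
its flux through $r=\lambda$ is
\[
\int_{r=\lambda}\bar h(Z,\partial_r)=\lambda^{-1}\int_{r=\lambda}|Z|^2\,,
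\]
a positive multiple of $\lambda^7$. This is impossible, so $\omega=0$.

We are left with $\bar h=r^{\xi+2}h_0$, where $h_0$ is a transverse
trace-free tensor on $\Sigma$. For such tensors (\ref{lich}) reduces to
\[
(\nabla^*\nabla-2\mathring R)\,h_0=\xi(\xi+5)\,h_0\quad\hbox{on }\Sigma\,,
\]
and $\xi(\xi+5)\le0$. On the transverse trace-free tensors of the squashed
$\CP^3$, this operator has exactly one negative eigenvalue, counted with
multiplicity \cite[Theorem 1.1]{Sch}, and it has no kernel \cite{MS,Sch}.
That eigenvalue gives at most {\it two} values of $\xi$. For $\CP^3/\iota$
the same bound follows by lifting to $\CP^3$. Adding the three
contributions gives

\begin{prop}\label{modes}
For equation (A), $\sum_{-4\le\xi\le0}\dim\cV_\xi\le N+3$.
\end{prop}

\section{Killing vectors and the proof of the theorem}

For a vector field $X$, the exact form $L_X\Phi$ is obtained by letting
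$\nabla X\in\mathfrak{gl}(8)$ act on $\Phi$. This action annihilates
$\Lambda^2_{21}$, and takes the trace-free symmetric part into
$\Lambda^4_-$ \cite{Joy}. So $L_X\Phi$ is anti-self-dual if $\dv X$ and
the component $\pi_7\,dX$ in $\Lambda^2_7$ both vanish. (We identify $X$
with a 1-form.)

Let $X$ belong to the space $\cH$ of Proposition \ref{lower}. Then
$|\nabla X|=O(r^\epsilon)$ for every $\epsilon>0$. As $M$ is Ricci-flat,
$\dv X$ and $dX$ are harmonic. By the Cheng--Yau gradient estimate
\cite{CY}, $\dv X$ is constant. It therefore vanishes on a subspace
$\cH_0$ of dimension at least $N+10+\delta$.

The Hodge Laplacian preserves $\Lambda^2_7$, and equals $\nabla^*\nabla$
there because the curvature operator annihilates $\Lambda^2_7$. So
$\pi_7\,dX$ solves (H), and if it is non-zero its degree is 0. On $\hat C$,
however, $\Lambda^2_7\cong TC$ has no parallel sections, so $\cV_0=0$ for
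this bundle. By Proposition \ref{upper}, $\pi_7\,dX=0$.

Thus for $X\in\cH_0$ the form $L_X\Phi$ is exact and anti-self-dual. If it
is non-zero, its degree is at most 0, and by Proposition \ref{vanish} it
is at least $-4$. By Propositions \ref{upper} and \ref{modes}, the linear
map $X\mapsto L_X\Phi$ has rank at most $N+3$ on $\cH_0$. The Lie algebra
$\fg$ of vector fields preserving $\Phi$ contains its kernel, and so
\begin{equation}
\dim\fg\ge(N+10+\delta)-(N+3)=7+\delta\,.\label{count}
\end{equation}

To identify $\fg$, choose bases that are orthonormal for the mean square,
in the metric $g_n$, over $\{\lambda_n\le r\le2\lambda_n\}$. The elements
of $\fg$ are Killing vectors, hence harmonic, so interior estimates bound
$X$ and $\nabla X$ in the middle of this annulus. The identity expressing
$\nabla^2X$ in terms of the curvature and $X$ carries these bounds to
every fixed rescaled annulus. The bases therefore subconverge to
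orthonormal invariant Killing vectors on $\hat C$. Their brackets converge
too, and so do their structure constants.

The invariant Killing vectors of $\hat C$ form the algebra
$\fsp(2)\oplus\R^\delta$. The limits thus span a subalgebra $\fg_\infty$
of it, with $\dim\fg_\infty=\dim\fg$. By (\ref{count}), its projection to
$\fsp(2)$ has dimension at least 7. Proper subalgebras of
$\fsp(2)=\mathfrak{so}(5)$ have dimension at most 6, so the projection is
onto. Taking commutators, we see that $\fg_\infty$ is $\fsp(2)$ or
$\fsp(2)\oplus\R$.

In both cases $H^2(\fg_\infty,\fg_\infty)=0$. By the rigidity theorem of
Nijenhuis and Richardson \cite{NR}, all nearby structure constants are
then obtained from those of $\fg_\infty$ by changes of basis close to the
identity. Hence $\fg\cong\fg_\infty$, and the bases can be chosen so that
their structure constants do not depend on $n$. Killing vectors of a
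complete manifold are complete, so $[\fg,\fg]\cong\fsp(2)$ integrates to
an action of $Sp(2)$. This establishes

\begin{prop}\label{action}
The group $Sp(2)$ acts on $M$ preserving $\Phi$. For any sequence of
dyadic scales tending to infinity, its generators converge to those of the
standard action on $\hat C$, along a subsequence and up to automorphisms
of $\fsp(2)$.
\end{prop}

It remains to check the hypotheses of section 2. The isotropy algebras at
principal points tending to infinity subconverge to a subalgebra of the
isotropy algebra of a point of $C$. They all lie in one compact conjugacy
class, so the principal isotropy algebra is conjugate to a subalgebra of
$\fsp(1)_L\oplus\fu(1)$. The orbits are compact and so have dimension at
most 7, which means that this subalgebra has dimension at least 3. It is
therefore $\fsp(1)_L\oplus\fu(1)$ or $\fsp(1)_L$. In the first case
Proposition \ref{six} applies.

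In the second case $t$ is the distance from the singular orbit, and
$t/r\to1$. Consider the quadratic form $X\mapsto t^{-2}|X(x)|^2$ on
$\fsp(2)$, where $x$ lies on the orbit at distance $t$. Compare it with
the bi-invariant metric that induces $R_1^2+R_2^2+R_3^2+\frac12P_a^2$ on
$S^7$. Its non-zero eigenvalues are the three numbers $4a_i^2/t^2$,
together with $2c^2/t^2$ four times. On the cone (\ref{cone}) the
corresponding form has eigenvalue 1 six times, and its other eigenvalues
vanish. By Proposition \ref{action}, six of our seven eigenvalues tend to
1 as $t\to\infty$, and one tends to 0. The latter cannot be $2c^2/t^2$,
because of its multiplicity, and by continuity it is $4a_i^2/t^2$ for a
fixed $i$. This is (\ref{asym}). Proposition \ref{seven} now applies, and
the proof of Theorem \ref{main} is complete.

\end{document}
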